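\documentclass{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}{{\bf Proof. }}{\hfill$\square$ \vskip .4cm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fh}{{\mathsf h}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Conformal invariance of domino tiling for all\\ boundary conditions of sublinear height}
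\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U$ be a bounded, finitely connected planar region with smooth boundary, and let $P_\eps\subset\eps\Z^2$ be any tileable polyominos converging to $U$. Suppose that the height function varies by $o(1/\eps)$ along each boundary component. We prove that the height fluctuations of a uniform domino tiling are asymptotically the Gaussian free field of $U$ plus an independent harmonic function whose values on the holes are discrete Gaussian. Nothing is assumed about the combinatorial structure of the boundary. In particular this answers, for smooth $U$, Kenyon's question about polyominos whose sides all have even length. The bound $o(1/\eps)$ cannot be relaxed to $O(1/\eps)$.
\end{abstract}

\noindent key words: Domino tilings, conformal invariance, Gaussian free field

\section{Introduction}
A random domino tiling should have a conformally invariant scaling limit whenever the boundary does not force a macroscopic slope on the height function. Kenyon \cite{K1} proved this for Temperleyan polyominos, whose corner squares lie in a single sublattice: the heights of the holes have a conformally invariant limit law. He identified the limiting field as the Gaussian free field when there are no holes \cite{K2}. With holes, Nicoletti \cite{N} showed that it is the free field plus a discrete Gaussian component; see \cite{BLR,B1} for Temperleyan graphs on surfaces. Russkikh treated piecewise Temperleyan and hedgehog boundaries \cite{R1,R2}, and Chelkak and Deiman treated cylinders with Temperleyan boundaries of opposite colors \cite{CD}.

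Each of these results needs a boundary with a special combinatorial structure. Even the case of unions of $2\times2$ blocks, raised in \cite[Section 8]{K1}, is listed as open in \cite{R2} and \cite{CD}. In this paper we remove the structural assumption altogether.

Let $U\subset\C$ be a bounded domain whose boundary consists of disjoint smooth Jordan curves $D_0,\dots,D_k$, where $k\ge0$ and $D_0$ is the outer one. Let $P_\eps$ be a tileable polyomino in $\eps\Z^2$ with $k+1$ boundary components, which converge to the $D_j$ as curves (uniformly, after parametrization). Each hole is assumed to contain equally many black and white squares, so that the height function is single-valued. We let $h$ be one quarter of Thurston's height function \cite{Th}, fixed on the outer boundary. Its increments along the boundary do not depend on the tiling, and our hypothesis is:
\begin{equation}\tag{H}
\text{$h$ varies by $o(1/\eps)$ along each boundary component of $P_\eps$.}
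\end{equation}

Let $N=(N_1,\dots,N_k)\in\Z^k$ be the heights of the holes in a uniform tiling, measured from their values in a fixed tiling. Let $G$ be the Dirichlet Green's function of $-\Delta$ in $U$, let $\omega_j$ be the harmonic measure of $D_j$, and put ${\bf Q}_{ij}=\int_U\nabla\omega_i\cdot\nabla\omega_j$ for $1\le i,j\le k$. Among the probability measures on $\Z^k$ with weights proportional to $\exp(-\frac\pi2\,n\cdot{\bf Q}n+t\cdot n)$, $t\in\R^k$, exactly one has a given mean $m\in\R^k$. Call it $\nu_m$.

\begin{thm}\label{main}
Assume {\rm(H)}. As $\eps\to0$, the total variation distance between the law of $N$ and $\nu_{\E N}$ tends to zero. The field
$$h-\E h-\sum_{j=1}^k(N_j-\E N_j)\,\omega_j$$
converges in law, against any finite family of test functions in $C_c^\infty(U)$, to the Gaussian free field with covariance $G/\pi$. It is asymptotically independent of $N-\E N$.
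\end{thm}

Since $G$, $\omega_j$ and $\bf Q$ are conformally invariant, the limit depends only on the conformal type of $U$ and on $\E N$ modulo $\Z^k$. The second dependence is unavoidable: already for Temperleyan polyominos the law varies with the marked boundary points \cite{N}. Hypothesis (H) cannot be weakened to $O(1/\eps)$, because a simply connected union of bricks from a brick wall has only one tiling.

The height is bounded along a boundary whose sides have even length, so we obtain the following.

\begin{cor}
Theorem \ref{main} holds for all tileable $P_\eps\to U$ whose sides have even length, and in particular for unions of $2\times2$ blocks. If $U$ is simply connected then $h-\E h$ converges to the Gaussian free field.
\end{cor}

Under (H) the coupling function need not converge, and we have no boundary value problem for it. We show instead that, after multiplication by a gauge built from one of its own columns, it is of order $\eps$ and has holomorphic subsequential limits (Theorem \ref{limit}). The boundary condition for the height is then obtained separately, from a conservation law whose boundary terms have a definite sign for every polyomino.

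Several ideas are borrowed. That bounds on the coupling function can replace its convergence is a principle of Chelkak, Laslier and Russkikh \cite{CLR}. Our square maps are the square tilings of \cite{BSST} and a close relative of the t-holomorphic functions of \cite{CLR}; see also \cite{KLRR}. The count of sign changes is in the style of \cite{GGT}, and the Markov chain in Section \ref{bounds} is the T-graph walk of \cite{KS}. The conservation law is an algebraic form of the linear drift of the tower-move dynamics \cite{LRS,W,LT}. The discrete Gaussian law was derived from general principles in \cite{CD} and, in greater generality, by Basok \cite{B2}. We give a short gauge argument for it in the spirit of \cite{Du}.

Section \ref{defs} sets up the graph, and Section \ref{DAF} contains estimates for discrete analytic functions. Section \ref{coupling} constructs the gauge, and Section \ref{asym} treats the coupling function in the interior of $U$. Section \ref{bdry} establishes the boundary condition. Theorem \ref{main} is proved in Section \ref{proof}, and Section \ref{rest} lists what is left open.

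\section{Definitions}\label{defs}
\subsection{Squares, nodes and heights}
We measure distances in lattice steps, except that subsets of $U$, test functions and limiting functions refer to the position rescaled by $\eps$. The {\bf bulk} is any fixed compact subset of $U$. Constants may depend on it, and $\eps$ is always small.

Squares are centered at the points of $\Z[i]$, with the origin white. Their corners are called {\bf nodes}. For adjacent squares $w$ (white) and $b$ (black), $e=wb$ denotes both the edge joining them and their common side, oriented with $w$ on the left. The increment of $h$ along this side is $dh(e)=1_e-\frac14$, where $1_e$ is the indicator of the domino. We extend $h$ to be constant on the unit square centered at each node.

\subsection{Removing unused edges}
Call a set $S$ of squares {\bf one-sided} if all edges leaving $S$ have their endpoint in $S$ of the same color. The number $s$ of dominos leaving such a set does not depend on the tiling. Contract each boundary component to a point. Then the sides separating $S$ from its complement form consistently oriented cycles.

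Sum $dh$ around a simple one. Its length is four times the number of dominos it crosses, up to an error $o(1/\eps)$ which occurs only if it meets the boundary. So if $s\le1$, each simple cycle either surrounds a single square or is {\bf short}: a path of length $o(1/\eps)$ with both ends on one boundary component.

By Hall's theorem, an edge used by no tiling leaves a one-sided set with $s=0$, and hence is crossed by a short path. Delete all such edges, and let $M$ be the component containing the bulk. A uniform tiling restricts to a uniform perfect matching of $M$. The graph $M$ is an induced subgraph of the lattice, and each of its edges lies in a perfect matching. Therefore \cite[Section 4.1]{LP} it is $2$-connected, $M\setminus\{w,b\}$ has a perfect matching for all $w,b$, and every nonempty proper set of black vertices has more neighbors than elements.

The faces of $M$ are unit faces, which we identify with their central nodes, and $k+1$ large faces, which we also call $D_0,\dots,D_k$. The nodes bordering a large face are joined to $\p P_\eps$ by noncrossing short paths, along which $dh$ is deterministic. Hence the boundaries of the large faces still converge as curves and satisfy (H), and $h(D_j)$ is defined up to a deterministic constant. Each bounded large face contains an even number of squares.

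Fix white vertices $w_0,w_1$ on the face $D_0$ which converge to different points.

\begin{lemma}\label{hall}
If $b,b'$ are the black squares at a node in the bulk, then $M\setminus\{w_0,w_1,b,b'\}$ has a perfect matching.
\end{lemma}
\begin{proof}
Otherwise Hall's theorem gives a one-sided set $S$ with $s=1$ that contains $w_0,w_1$ but neither $b$ nor $b'$. Every component of $S$ or of its complement is left by at least one domino, so both sets are connected. They are therefore separated by one simple cycle, which must be short. A short path cuts off a set of diameter $o(1/\eps)$ near the boundary. Such a set contains neither $b$ nor both of $w_0,w_1$, a contradiction.
\end{proof}

\subsection{The Kasteleyn matrix}
Put $\eta=1$ on even rows, and $\eta_b=i$, $\eta_w=-i$ on odd rows. For edges of $M$ let
$$K(w,b)=\eta_w(b-w)\eta_b\in\{\pm1\}.$$
The product of these signs around any face of degree $2m$ is $(-1)^{m+1}$, so $|\det K|$ counts matchings \cite{Kas}. The same remains true after deleting pairs of vertices, each pair from one face.

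The letters $f$ and $g$ denote real functions on black and on white vertices. Their {\bf poles} are the vertices where $Kf\ne0$, respectively $gK\ne0$. Write $f_w=K^{-1}(\cdot,w)$ and $g_b=K^{-1}(b,\cdot)$. Away from the poles,
$$dH_{g,f}(wb)=g(w)K(w,b)f(b)$$
defines, locally, a function $H_{g,f}$ on the faces of $M$.

Let $X=\sum\tau_e1_e$. By the determinantal formula of \cite{K3},
\begin{equation}\label{det}
\E e^X=\det(1+{\mathcal T}),\qquad {\mathcal T}(e,e')=(e^{\tau_e}-1)K(e)K^{-1}(b_e,w_{e'}).
\end{equation}
If each weight is multiplied by $e^{t\tau_e}$, the derivative of $K^{-1}$ at $t=0$ is the {\bf response kernel} $\cK$, and
\begin{equation}\label{resp}
\cK(b,w)=-\sum_e\tau_e\,dH_{g_b,f_w}(e),\qquad \Cov(1_{wb},X)=K(w,b)\cK(b,w)\ \text{ if }\tau_{wb}=0.
\end{equation}
Finally, the cycles in the union of two independent matchings are oriented independently and uniformly. So for any faces $x,y,z$,
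\begin{equation}\label{loops}
\Cov\bigl(h(x)-h(z),h(y)-h(z)\bigr)=\tfrac12\E\,\#\{\text{cycles separating $z$ from both $x$ and $y$}\}.
\end{equation}

\section{Discrete analytic functions}\label{DAF}
\subsection{Square maps}
We write $B_r$ for a square box of side about $2r$; boxes in one formula are concentric. Let $\Phi$ be a complex function on nodes, extended linearly along sides. It is a {\bf $\delta$-square map} if it sends the boundary of each black square into a line, and the corners of each white square $w$ to points $c_w+a_w\xi_l$, where $\xi_1,\dots,\xi_4$ are within $\delta$ of the corners $(\pm1\pm i)/2$, in the same order. We always take $\delta$ small.

Thus $\Phi(\p w)$ bounds a positively oriented, nearly square quadrilateral $Q_w$, possibly a point, while black squares enclose no area. The winding number of the image of a contour about a generic point counts the enclosed $Q_w$ containing that point. In particular the image of a box lies in the convex hull of the image of its boundary.

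For a $1$-form $\alpha$ and a compactly supported function $\varphi$ on squares, Stokes' theorem gives
\begin{equation}\label{stokes}
\sum_w\varphi(w)\int_{Q_w}d\alpha=\sum_{wb}(\varphi(w)-\varphi(b))\int_{\Phi(wb)}\alpha .
\end{equation}
Take $\alpha=-\Im\zeta\,d\Re\zeta$ and let $\varphi$ be the square of a cutoff. The Cauchy--Schwarz inequality then gives the second estimate in
\begin{equation}\label{cacc}
\bigl(\osc_{B_{r/2}}\Phi\bigr)^2\le C\sum_{w\in B_{3r/4}}|a_w|^2\le C'r^{-2}\sum_{x\in B_r}(\Im\Phi(x))^2 .
\end{equation}
The first holds because some $\p B_s$ with $r/2\le s\le3r/4$ has an image of length at most $C(\sum|a_w|^2)^{1/2}$. We call $\sum|a_w|^2$ the {\bf energy}.

\begin{lemma}\label{length}
There are $c,C>0$ with the following property. Let $\Phi$ be a nonvanishing $c$-square map on $B_r$, $r\ge C$, and suppose $\arg\Phi$ has a continuous branch of oscillation at most $A\le cr$. Then $\osc_{B_{r/2}}\log|\Phi|\le CA$.
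\end{lemma}
\begin{proof}
Let $\rho$ be a generic value of $|\Phi|$ on $B_{r/2}$. Follow the circle $|\zeta|=\rho$ counterclockwise through a quadrilateral $Q_w$ until it leaves through the image of a side $wb$. The closed path $\Phi(\p b)$ covers this point equally often in both directions. Pairing these passages, we continue into a quadrilateral on the other side of the line.

The argument increases strictly, so no arc is repeated, and we eventually leave $B_r$. By then we have visited at least $r/5$ white squares and turned through an angle at most $A$. So at least $r/10$ quadrilaterals cut from the circle an arc of angle at most $s=10A/r$.

Fix $Q_w$. If the ends of such an arc lie on one side of $Q_w$, then $\rho$ is within a factor $1+Cs$ of the distance from $0$ to the line of that side. Otherwise $\rho$ is within that factor of the modulus of a corner. The set of such $\log\rho$ therefore has measure at most $Cs$. Integrating over $\log\rho$ gives $\frac r{10}\osc\log|\Phi|\le Cr^2s$.
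\end{proof}

If $\Re\Phi\ge0$ on $B_r$, we may add a constant to make $\Phi$ real where $\Re\Phi$ is least on $B_{r/2}$. The lemma then yields the Harnack inequality
\begin{equation}\label{harnack}
\osc_{B_{r/2}}\Phi\le C\min_{B_{r/2}}\Re\Phi .
\end{equation}

\begin{lemma}\label{compact}
Let $\Phi_n$ be $\delta_n$-square maps on $B_{r_n}$, with $\delta_n\to0$ and $r_n\to\infty$. Suppose they do not vanish and their arguments have branches of oscillation at most $A_n=o(r_n)$. Then, for suitable constants $c_n$, a subsequence of $(\log\Phi_n(r_nz)-c_n)/A_n$ converges locally uniformly to a holomorphic function. If instead the $\Phi_n$ are uniformly bounded, the same conclusion holds for $\Phi_n(r_nz)$.
\end{lemma}
\begin{proof}
Drop the index and put $L=\log\Phi-c$. By Lemma \ref{length} we may assume $|L|\le CA$ on any fixed smaller box. Let $s_w$ be the area of $\log Q_w$, and let $d_1,d_2$ be the increments of $L$ along the diagonals $1+i$ and $-1+i$ of $w$. Comparing the size of $Q_w$ with its distance from $0$ shows that:
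\begin{itemize}
\item the perimeter of $\log Q_w$ is at most $C(\sqrt{s_w}+s_w)$;
\item $\Im L$ varies by at most $C\min(1,A,\sqrt{s_w})$ along a side;
\item $|d_2-id_1|\le C(\delta\sqrt{s_w}+s_w)$.
\end{itemize}
Formula (\ref{stokes}) with $\alpha=\Re L\,d\Im L$ now gives $\sum s_w\le CA^2$ on smaller boxes.

Fix a small $\rho$. Around any node, some box of radius between $\rho r$ and $\sqrt\rho\,r$ has a boundary whose image under $L$ has length at most $CA|\log\rho|^{-1/2}+CA^2/(\rho r)$. The convex hull property, applied to $L$, gives equicontinuity.

For a test function $\varphi$ we have $(Ar)^{-1}\sum\varphi(w/r)(d_2-id_1)=O(\delta+A/r)$. The diagonals of white squares line up end to end, so summation by parts gives the Cauchy--Riemann equations in the limit. For bounded maps, apply this to $1+t_n\Phi_n$ with $t_n\to0$.
\end{proof}

\subsection{Frames}
A {\bf frame} is a complex function $E=\bar\eta\hat E$ on black squares with $KE=0$, that is, $\sum_b(b-w)\hat E(b)=0$. It is {\bf $\delta$-flat} if $|\hat E(b)/\hat E(b')-1|\le\delta$ whenever $b,b'$ share a corner. Given a flat frame, put $\varrho_w=\eta_w\hat E(w+1)$ and define $\Phi_f$ and $\cH_g$ by
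\begin{align*}
f(b)&=\Re\bigl(E(b)\Phi_f(x)\bigr)\quad\text{for both black squares $b$ at the node $x$},\\
d\cH_g(wb)&=g(w)K(w,b)E(b).
\end{align*}
Then $dH_{g,f}=\Re(\Phi_f\,d\cH_g)$. When $\hat E\equiv1$ we write $F$ for $\Phi_f$; it is the sum of the two values of $\eta f$ at the node. In general $F=\hat E\Phi_f(1+O(\delta))$.

Away from poles, $\Phi_f$ and the local branches of $\cH_g$ are $C\delta$-square maps. For $\cH_g$ this is immediate, with $a_w=-i\varrho_wg(w)$. For $\Phi_f$ the condition at black squares is part of the definition. At a white square the solutions of $Kf=0$ form a three-dimensional space, in which the functions $\Re(cE)$ give constant $\Phi_f$. So $Q_w$ is a real multiple of a fixed quadrilateral, up to translation. That quadrilateral is a square when $\hat E$ is constant, and its shape depends smoothly on the ratios of $\hat E$.

\begin{lemma}\label{flat}
For each $\delta>0$ there is $\delta'>0$ with the following property. Suppose $f$ has no poles in $B_r$, $r\ge1/\delta'$, and $F$ does not vanish there and has $\osc\arg F\le\delta'r$. Then $|F(x)/F(x')-1|\le\delta$ for adjacent nodes at the center of $B_r$.
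\end{lemma}
\begin{proof}
For small $\lambda\in\C$ put $\hat E_\lambda(z)=\exp(\lambda\Re z+\lambda'\Im z)$, where $\sinh\lambda'=i\sinh\lambda$. This is an $O(|\lambda|)$-flat frame. Let $\Phi_\lambda$ represent $f$ in it. A side $wb$ contains a zero of $\Phi_\lambda$ exactly when $f(b)=0$ and the other two values of $f$ at its ends have product $\le0$. This condition does not involve $\lambda$, so $\log\Phi_\lambda$ depends continuously on $\lambda$. At nodes,
\begin{equation}\label{change}
\log\Phi_{\lambda_*}(x)=\log\Phi_\lambda(x)-(\lambda_*-\lambda)\bigl[x+O\bigl(1+(|\lambda|+|\lambda_*|)|x|\bigr)\bigr].
\end{equation}

We claim there are constants $q\in(0,\frac12)$, $\delta_1$ and $r_1$ as follows. If $|\lambda|\le\delta_1$, $r\ge r_1$ and $\osc_{B_r}\arg\Phi_\lambda\le A\le\delta_1r$, then some $\lambda_*=\lambda+O(A/r)$ has $\osc_{B_{qr}}\arg\Phi_{\lambda_*}\le qA/2$.

Indeed, by Lemma \ref{compact}, when $\delta_1$ and $1/r_1$ are small, $(\log\Phi_\lambda(rz)-c)/A$ is as close as we like to a holomorphic function $L$ with $\osc\Im L\le1$. Take $\lambda_*=\lambda+AL'(0)/r$. By (\ref{change}), the new oscillation is $CAq^2$ plus an arbitrarily small multiple of $A$. Choosing $q$ first proves the claim.

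Iterate from $\lambda=0$. The ratio $A/r$ halves at each step, so $\lambda$ stays $O(\delta')$. At a scale comparable to $r_1$ the oscillation is $O(\delta')$, and Lemma \ref{length} finishes the proof.
\end{proof}

\section{The coupling function}\label{coupling}
\subsection{Signs}
A corner $(b,w,b')$ of a face is a {\bf change} of $f$ if $K(w,b)f(b)$ and $K(w,b')f(b')$ have opposite signs. Changes of $g$ are defined in the same way at black corners.

To deal with zero values, multiply the edge weights by generic positive numbers close to $1$. All entries of the inverse matrix are then nonzero, since $M\setminus\{w,b\}$ has a matching. Write $f$ as a combination of the $f_w$ over its poles, and perturb the coefficients too. We give the values of $f$ the signs obtained along a sequence of such perturbations tending to zero.

\begin{lemma}\label{signs}
If $f$ has $p\ge1$ poles, each face has at most $2p-1$ white corners that are not changes. If $p=1$, each face has exactly one, the pole has no changes, and every other white vertex has exactly two.
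\end{lemma}
\begin{proof}
By the sign rule, the number of white corners of a face that are not changes is odd. If $M$ has $2n$ vertices and face degrees $2m$, Euler's formula gives $\sum(m-1)=2n-2$. This bounds the total number of changes. On the other hand, every white vertex that is not a pole has at least two changes.
\end{proof}

\begin{lemma}\label{maxp}
Let $\Gamma$ be a simple closed path of nodes in the bulk, with no poles of $f$ or $g$ on one side of it. On all faces on that side, large faces included, $H_{g,f}$ is single-valued and lies between its minimum and its maximum on $\Gamma$.
\end{lemma}
\begin{proof}
After perturbation all increments are nonzero. At a local extremum the numbers $g(w)K(w,b)f(b)$ would alternate in sign around a face of degree $2m$. Their product would have sign $(-1)^m$, contrary to the sign rule.
\end{proof}

Let $f$ have one pole, and let $\theta$ be the argument of the function $F$ formed from the signs of $f$. Let $4p(wb)$ be the number of changes among the two corners at $w$ next to the edge $wb$. Checking the four cases gives
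\begin{equation}\label{phase}
d\theta(e)=2\pi\bigl(p(e)-\tfrac14\bigr).
\end{equation}
Along a path where $F\ne0$, $\theta$ stays within $\pi/4$ of a branch of $\arg F$. By Lemma \ref{signs}, $\theta$ has period $-2\pi$ around a pole in the bulk and no period around any other square there.

\subsection{The gauge}
Let $f_0=f_{w_0}$, and let $F_0$ be the corresponding function on nodes.

\begin{prop}\label{gauge}
In the bulk $F_0$ does not vanish, and $F_0(x)/F_0(x')\to1$ uniformly over adjacent nodes.
\end{prop}
\begin{proof}
By Lemma \ref{hall} the minor of $K^{-1}$ with rows $b,b'$ and columns $w_0,w_1$ is nonzero. So $F_0\ne0$ at nodes. Suppose $F_0$ vanishes inside a side of $b$. Then $f_0(b)=0$, and two squares $Q_w,Q_{w'}$ touch the origin from opposite sides of the line containing $F_0(\p b)$. Whichever sign $f_0(b)$ is given, $\theta$ winds around $w$ or $w'$. This is impossible.

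We next bound the variation of $\theta$ near each $D_j$. For a vertex $v$, let $n(v)$ be the number of its corners in large faces, and put $t(v)=\deg v+n(v)-4$. This is the turning of the boundary at $v$, in right angles. By Lemma \ref{signs}, $p$ sums to $1$ at each white vertex other than $w_0$. At a black vertex $b$ it sums to $1+t(b)/4$, except that the two neighbors of the exceptional corner of a large face each lose $\frac14$.

Let $\gamma$ be a simple path from $D_j$ to $D_j$ with a bounded number of turns, cutting off on its left a set that meets no other large face. Let $T_B$ and $T_W$ be the sums of $t$ over the black and the white vertices of that set. Summing the flows $p(e)-1_e$ and $1_e-\frac14$ over the set gives
$$\frac1{2\pi}\int_\gamma d\theta=\int_\gamma dh-\frac{T_B}4+O(1),\qquad T_B-T_W=4\int_\gamma dh+O(1).$$
Also $T_B+T_W=O(1)$, since a simple closed curve turns through four right angles. By (H), $\int_\gamma d\theta=o(1/\eps)$.

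For a closed contour around a hole the same count is exact. It gives $T_B=T_W=2$ and $\oint d\theta=-2\pi(\frac24-\frac12)=0$. So $\log F_0$ is single-valued in the bulk.

Fix $\delta>0$, and let $\Gamma_j$ be a fixed staircase following the curve at distance $\delta$ from $D_j$. An arc of $\Gamma_j$ can be completed to a path $\gamma$ by adding $O(\delta/\eps)$ steps. Hence $\osc_{\Gamma_j}\theta\le C\delta/\eps+o(1/\eps)$. In the region bounded by the $\Gamma_j$, the winding numbers of the curves $\log F_0(\Gamma_j)$ count the sets $\log Q_w$ covering a point. So a generic value of $\arg F_0$ in this region is also taken on some $\Gamma_j$. The range is an interval, and thus has length at most $C\delta/\eps+o(1/\eps)$. As $\delta$ is arbitrary, Lemma \ref{flat} applies.
\end{proof}

From now on we use the frame
$$\hat E(b)=F_0\bigl(b+\tfrac{1+i}2\bigr)=(\eta f_0)(b)+(\eta f_0)(b+1+i).$$
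It solves the equation by translation invariance, is $o(1)$-flat in the bulk, and satisfies $\Re E=f_0$. Its modulus may vary by a factor $e^{o(1/\eps)}$ across the bulk. We abbreviate $\Phi_{f_w}$ to $\Phi_w$.

\section{Asymptotic values of the coupling function}\label{asym}
\subsection{Bounds}\label{bounds}
For $r=\frac12,1,2,\dots$ put
$$m_r(w)=r\,|\varrho_w|\max\{|\Phi_w(x)|:\ x\text{ in the bulk},\ r\le|x-w|\le2r\}.$$

\begin{prop}\label{bound}
For every box $B_r$, the sum of $m_r(w)^2$ over the white squares of the bulk in $B_r$ is at most $Cr^2$.
\end{prop}
\begin{proof}
Fix a node $x$ with black squares $b,b'$, and let $g^x(w)=\Im\Phi_w(x)$. This is a multiple of $f_0(b')g_b-f_0(b)g_{b'}$. It vanishes at $w_0$, and $g^xK=O(1/|E(b)|)$ at its poles $b,b'$. Write $\cH=\cH_{g^x}$ and $H=\Re\cH=H_{g^x,f_0}$. The function $H$ is single-valued once $x$ is split into two nodes, one for each white square at $x$. We normalize it to vanish on the faces around $w_0$. Boxes below are centered at $x$.

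{\it Step 1: outside a box, $H$ lies in the convex hull of $0$ and its values on the boundary of the box.} It suffices to prove this for perturbed weights. A face not adjacent to $w_0$ has a unique white corner $w$ that is not a change of $f_0$. The partial sums of $K(w,\cdot)f_0$ around $w$ are extreme at the two changes. So the value of $H$ on our face is a convex combination of its values on those two faces, with coefficients depending only on $f_0$.

This defines a Markov chain on faces, which we stop at the faces around $w_0$. The probability of never stopping is harmonic for the chain, and therefore has the form $H_{g,f_0}$ with $g(w_0)=0$ and $gK=0$. As $K$ is invertible, it vanishes. The claim follows.

{\it Step 2: the energy of $\cH$ on each dyadic annulus of large radius is bounded.} Unless $H$ vanishes outside $B_{r/2}$, we may assume, changing its sign if necessary, that $t_1=\max_{\p B_{r/2}}H>0$. Let $t_2=\max_{\p B_r}H\le t_1$ and $\psi=\min((H-t_2)_+,t_1-t_2)$.

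Sum $\oint\psi\,d\Im\cH$ over the squares of $B_r$. The total is zero, since $\psi=0$ on $\p B_r$. Black squares contribute nothing except for $b$ and $b'$. The images of their boundaries are paths on a line whose ends are $O(1)$ apart, and they contribute $O(t_1-t_2)$. A white square contributes the area of $Q_w\cap\{t_2<\Re\zeta<t_1\}$, which is at least $c(\osc_w\psi)^2$.

By Step 1, $\psi=t_1-t_2$ somewhere on every $\p B_s$ with $r/4\le s\le r/2$. Since $\psi$ vanishes on $\p B_r$, this forces $\sum_w(\osc_w\psi)^2\ge c(t_1-t_2)^2$. Hence $t_1-t_2\le C$.

Now $t_1-H$ is nonnegative outside $B_{r/2}$ and is at most $C$ at a point of $\p B_r$. Applying (\ref{harnack}) and (\ref{cacc}) along chains of boxes gives
\begin{equation}\label{green}
\sum_{w:\ r\le|w-x|\le2r}|\varrho_w|^2\,(\Im\Phi_w(x))^2\le C .
\end{equation}
When $r$ is of order $1/\eps$ the chains reach the whole bulk, and (\ref{green}) holds there too.

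{\it Step 3.} By (\ref{cacc}), the squared oscillation of $\Phi_w$ on the annulus of radius $r$ about $w$ is at most $Cr^{-2}\sum_x(\Im\Phi_w(x))^2$, summed over a slightly larger annulus. For $r$ of order $1/\eps$ we use a connected compact set surrounding $w$ in place of the annulus.

The maximum of $|\Phi_w|$ there is at most a constant times this oscillation. Otherwise the function $F$ of $f_w$ would be close to a constant multiple of $F_0$ on a contour around $w$, whereas it winds once by (\ref{phase}). Summing over $w$ and using (\ref{green}) proves the proposition for $r\ge r_0$. Smaller $r$ follow from the ordinary maximum principle, because $f_w$ is harmonic on each black sublattice apart from bounded sources.
\end{proof}

In particular $\cH_{g_b}$ has energy at most $C|E(b)|^2$ on each dyadic annulus about $b$. We write $m(w)$ for a sum of boundedly many $m_r(w)$ with $r$ of order $1/\eps$. Its mean square over the bulk is bounded.

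Average the total variation of $H_{g_b,f_w}$ over a family of parallel contours, and apply Lemma \ref{maxp}. This gives two estimates, both valid on {\it all} faces, large ones included. If $w,b$ are adjacent and $r\le c/\eps$, then
\begin{equation}\label{near}
\osc H_{g_b,f_w}\le C\,m_r(w)/r\quad\text{outside the box $B_{4r}$ about $w$}.
\end{equation}
If $w,b$ lie in a compact set on one side of a fixed simple closed curve in $U$, then
\begin{equation}\label{far}
\osc H_{g_b,f_w}\le C\eps\,m(w)\,|E(b)/\varrho_w|\quad\text{on the other side}.
\end{equation}

\subsection{The limit}
\begin{thm}\label{limit}
Every sequence $\eps\to0$ has a subsequence along which
$$\frac{|\varrho_w|}\eps\left(\Phi_w(x)-\frac\eps\pi\Bigl[\frac{S_+(x,w)}{\varrho_w}+\frac{S_-(x,w)}{\bar\varrho_w}\Bigr]\right)\longrightarrow0 .$$
Here $S_+(x,z)-1/(x-z)$ and $S_-(x,z)$ are holomorphic in $x\in U$, and are respectively holomorphic and antiholomorphic in $z\in U$. For $x$ and $w$ in disjoint compact sets, the maximum over $x$ tends to zero in mean square over $w$.
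\end{thm}
\begin{proof}
For $\alpha\in\C$ let $g(w)=\Re(\alpha\Phi_w(x))$. Then $\cH_g$ has period $-\alpha$ around $x$ and bounded energy on dyadic annuli. By Lemma \ref{compact} it has a subsequential holomorphic limit $\cH$, whose derivative has at most a simple pole. By linearity in $\alpha$ we can write
$$2\pi i\,\cH'(z)=\alpha S_+(x,z)+\bar\alpha\,\overline{S_-(x,z)},$$
with $S_\pm$ as stated in the variable $z$.

Each $a_w=-i\varrho_wg(w)$ lies on the line $i\varrho_w\R$, and these lines are asymptotically perpendicular for white squares sharing a corner. Let $\Pi_w$ be the orthogonal projection on this line. Local averages of $a_w/\eps$ over white squares tend to $\cH'$. By (\ref{stokes}) the areas converge, so local averages of $|a_w/\eps|^2$ tend to $2|\cH'|^2$. Expanding the square, the average of $|a_w/\eps-2\Pi_w\cH'|^2$ tends to $(2-4+2)|\cH'|^2=0$. This is the asserted formula for one $x$.

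By Lemma \ref{compact}, the functions $|\varrho_w|\Phi_w/(\eps m(w))$ are asymptotically equicontinuous. So a countable dense set of points $x$ suffices. Finally, for real $\varphi\in C_c^\infty(U)$, the sums $\eps\sum_w\varphi(w)\Re(\alpha\varrho_w)\Phi_w$ are bounded square maps away from the support of $\varphi$. Their limits are holomorphic, and hence $S_\pm$ are holomorphic in $x$.
\end{proof}

We work along such a subsequence from now on, and pass to further ones without comment.

\subsection{Cumulants}
Let $\bf S$ be the integral operator on $U$ with matrix kernel
$$\frac1\pi\begin{pmatrix}S_+&S_-\\ \overline{S_-}&\overline{S_+}\end{pmatrix}.$$
For $a,\tilde a\in C_c^\infty(U)$ put $X=\int(a\,\p h+\tilde a\,\bar\p h)$ and ${\bf A}=\frac1{2i}\operatorname{diag}(a,-\tilde a)$. Every $\int h\phi$ with $\phi\in C_c^\infty(U)$ and $\int\phi=0$ has this form. For general $\phi$ define
$$X^j_\phi=\int(h-h(D_j))\phi,\qquad u^j_\phi(x)=\pi\Cov\bigl(h(x)-h(D_j),X^j_\phi\bigr).$$

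\begin{prop}\label{cum}
For $n\ge3$, the $n$th cumulant of $X$ tends to $(-1)^{n-1}(n-1)!\tr({\bf SA})^n$. Two such variables with disjoint supports have limiting covariance $-\tr({\bf SASA}')$. If $\int\phi=0$, then $u^j_\phi$ is bounded uniformly over all faces and all $\eps$. Modulo constants it converges in $U$ to $G\phi$ plus a harmonic function.
\end{prop}
\begin{proof}
Up to a constant, $X=\sum\tau_e1_e$ with $\tau_{wb}=\frac\eps2(a\bar v+\tilde av)+O(\eps^2)$, where $v=i(b-w)$. Conjugate the matrix in (\ref{det}) by $|E|$. Its entries at distance about $r$ from the diagonal are then $O(\eps m_r/r)$.

By Proposition \ref{bound}, this part of the matrix has Hilbert--Schmidt norm $O(1)$ and operator norm $O(\eps r)$. So its Schatten $3$-norm is $O((\eps r)^{1/3})$. Entries within $\rho/\eps$ of the diagonal therefore contribute $O(\rho^{1/3})$ to traces of order $n\ge3$. The nonlinear terms of $e^{\tau_e}-1$ contribute $O(\eps|\log\eps|)$ to these cumulants.

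Away from the diagonal, substitute Theorem \ref{limit}. The four edges at $w$ combine through
$$\sum_b\tau_{wb}K(w,b)E(b)=-2i\eps(a+o(1))\varrho_w,\qquad \sum_b\tau_{wb}K(w,b)\overline{E(b)}=2i\eps(\tilde a+o(1))\bar\varrho_w .$$
Terms containing $(\varrho_w/\bar\varrho_w)^{\pm1}$ cancel between neighboring white squares. What remains is a Riemann sum for the stated trace.

By (\ref{resp}) and (\ref{near}), the edges at distance about $r$ from $x$ contribute $O(\eps r)$ to $\Cov(h(x)-h(D_j),X)$. This proves the uniform bound, and shows that the diagonal contributes nothing in the limit. Off the diagonal, the limiting covariance of $\p h(x)$ and $\p h(z)$ is $S_+(x,z)S_+(z,x)/4\pi^2$. This differs from $\p_x\p_zG/\pi$ by a holomorphic function. That of $\p h(x)$ and $\bar\p h(z)$ is $-S_-(x,z)\overline{S_-(z,x)}/4\pi^2$, which is regular. The last assertion follows.
\end{proof}

\section{Boundary values of the height}\label{bdry}
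Fix $j$. We shall prove that the limiting covariance of $h-h(D_j)$ vanishes on $D_j$. The difficulty is that near the boundary there is a layer, many lattice steps thick, in which none of the preceding asymptotics apply.

\subsection{A conservation law}
Let $d\in\{1+i,1-i\}$. A smooth function $\chi$ on the plane is {\bf $d$-admissible} if it vanishes near the other boundary components and its gradient is parallel to $d$ in a neighborhood of $D_j$. We consider two kinds of function $H$, each equal to zero on the large face $D_j$:
\begin{enumerate}
\item[(i)] $H=H_{g,f}$, where $f,g$ have boundedly many poles, all in the bulk, and both $\Phi_f$ and the energy of $\cH_g$ are bounded on compact sets away from the poles;
\item[(ii)] $H=u^j_\phi$ with $\phi\ge0$.
\end{enumerate}

\begin{lemma}\label{law}
There is a signed measure $\mu^d_\eps$, supported within $O(1)$ steps of the boundary of the face $D_j$, with the following property. For $d$-admissible $\chi$ vanishing near the poles, or near the support of $\phi$,
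\begin{equation}\label{green2}
\mu^d_\eps(\chi)=2\eps^2\sum H\,\Delta\chi+o\Bigl(1+\eps^2\sum|H|\Bigr).
\end{equation}
The first sum is over one of the two checkerboard classes of nodes, and the second is over the support of $\chi$. In case {\rm(ii)} the measure is positive. In case {\rm(i)}, consider a boundary arc that keeps a few steps away from the corners that are not changes of $f$ or $g$. Along it, the measures for both values of $d$ have one common sign.
\end{lemma}
\begin{proof}
By symmetry take $d=1+i$. In case (i) put $\cK(b,w)=f(b)g(w)$. In case (ii) let $\cK$ be the response kernel of $\pi X^j_\phi$, written using paths to $D_j$ that avoid the place under consideration. Other such paths give a gauge transformation that is locally constant there, so the entries used below do not depend on the choice.

Let $\cC(w,b)=\eta_w\eta_b\cK(b,w)$, and set it to zero unless $w,b\in M$. Then $dH(wb)=(b-w)\cC(w,b)$, and $\cC$ satisfies the Cauchy--Riemann equation in each variable at vertices of $M$.

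{\it The current.} A node $x$ has type I if the squares $x\pm d/2$ are white, and type II otherwise. It is {\bf active} if both of these squares, and at least one of the other two at $x$, belong to $M$. For $x$ of type I and $w=x-d/2$, call the sides from $x$ to $x+1$ and $x+i$ {\bf links}. Define an antisymmetric current by
$$J(x,x+1)=-i\,\cC(w,w+2+i),\qquad J(x,x+i)=\cC(w,w+1+2i),$$
except that $J=0$ on a link with no active endpoint. On all other sides let $J$ be the increment of $H$. Put $\dv J(x)=\sum_{x'}J(x,x')$.

At an active node of type I, the equation for $\cC(w,\cdot)$ at $w+d$ reads
$$-i\,\cC(w,w+2+i)+\cC(w,w+1+2i)=2H(x)-H(x-1)-H(x-i).$$
At an active node of type II, with $b=x+d/2$, the equation for $\cC(\cdot,b)$ at $b-d$ reads
$$-i\,\cC(b-2-i,b)+\cC(b-1-2i,b)=H(x+1)+H(x+i)-2H(x).$$
Both say that $\dv J(x)=0$.

{\it Signs.} An inactive node $x$ lies in the large face. Its divergence consists of values of $H$ just inside boundary edges, and of currents along links to active nodes $x'$. Consider a nonzero term of the second kind, with $x'=w+d/2$ of type I and $x=x'+1$. Put $b=w+2+i$. Then $w+1\notin M$, and $w,\,w+i,\,w+d,\,b$ is a path along the boundary of the face. The term is $i\,\cC(w,b)$.

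In case (i), if the corner at $w+d$ is a change of $f$, this has the sign of $i\,\cC(w,w+i)=H(x'-1)$. That is again a value just inside a boundary edge. The values inside two consecutive boundary edges have the same sign when the corner between them is a change. This proves the claim about signs.

In case (ii), $H\ge0$ by (\ref{loops}). The term $i\,\cC(w,b)$ is the derivative, under the tilt by $\pi X^j_\phi$, of the partition function of $M\setminus\{w,b\}$ divided by that of $M$. The sign in this identification comes from Lemma \ref{signs} for $f_w$. Superimpose independent matchings of the two graphs. The cycles contribute nothing on average to the difference of heights. The path from $w$ to $b$ raises the first height by one on the side containing the three boundary edges above. So the derivative is nonnegative.

The other three kinds of link are obtained by reflecting, or by exchanging the colors. An exchange reverses both the sign of the ratio and the direction of the height change.

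{\it Summation.} Let $\chi_*$ equal $\chi$ at nodes of type I and $\chi(\cdot-d/2)$ at nodes of type II. Define $J'$ and $\chi_*'$ in the same way with $-d$ in place of $d$, and put
$$\mu^d_\eps(\chi)=\tfrac12\sum_x\bigl(\chi_*\dv J+\chi_*'\dv J'\bigr).$$
Let $t=(1-i)/2$ and $D\chi(x)=\chi(x+d/2)-\chi(x-d/2)$. The increments of $\chi_*$ are $\pm\eps\p_t\chi+O(\eps^2)$ along links, and $D\chi\pm\eps\p_t\chi+O(\eps^2)$ along the other sides leaving a node of type II. Near $D_j$ they are {\it exactly} $0$ and $D\chi$. After summation by parts, the terms in $D\chi$ from the two currents add up to
$$-\tfrac12\sum_{\rm II}D\chi(x)\bigl[H(x+1)+H(x+i)-H(x-1)-H(x-i)\bigr]=\eps^2\sum_{\rm I}H\,\bigl(\p_d^2\chi+O(\eps)\bigr).$$

All other terms lie in the bulk. There $\cK(\cdot,w)$ has no poles in a macroscopic disc about $w$, and it is $O(\eps m(w)|E/\varrho_w|)$ with $m$ bounded in mean square; in case (ii) this is (\ref{far}). By Lemma \ref{compact} and the flatness of $E$, moving $b$ by $2$ or $2i$ changes $\cC(w,b)$ by $o(\eps)m(w)$. So we may replace $J(x,x+1)$ by $H(x)-H(x-1)$, and $J(x,x+i)$ by $H(x)-H(x-i)$. A second summation by parts shows that these terms give $\eps^2\sum_{\rm I}H\,\p_{1-i}^2\chi$, up to the stated error. Since $\p_{1+i}^2+\p_{1-i}^2=2\Delta$, this proves (\ref{green2}).
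\end{proof}

\subsection{The covariance is finite}
Fix $\phi\ge0$ of integral one, and let $V_j=\pi\Var X^j_\phi$. By (\ref{far}) and Proposition \ref{cum}, $u^j_\phi-V_j$ is bounded in $L^2$ on compact sets. Changing $\phi$ changes $u^j_\phi$ by a uniformly bounded function.

\begin{lemma}\label{finite}
The $V_j$ are bounded. The sum $\eps^2\sum u^0_\phi$ near $D_0$ is bounded, and for $j\ge1$ the function $u^j_\phi$ is uniformly bounded near $D_j$.
\end{lemma}
\begin{proof}
Taking $\chi=1$ near $D_j$ in (\ref{green2}) shows that the positive measure $\mu^d_\eps$ has mass $O(1)$, up to the error term. Next take $\chi=(\Re z+\Im z)^2/4$ near $D_j$, so that $\Delta\chi=1$ there. Let $\Sigma_j\ge0$ be the contribution to $2\eps^2\sum u^j_\phi$ of the nodes within $\delta$ of $D_j$. We obtain
$$\Sigma_j\pm(\alpha_j+O(\delta))V_j=O_\delta(1)+o(V_j+\Sigma_j).$$
Here $\alpha_j$ is the area enclosed by $D_j$, and the sign is $+$ exactly when $j=0$. This settles $j=0$.

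Let $j\ge1$, and let $x$ be near $D_j$. We claim that $\Cov(h(x)-h(D_j),X^0_\phi)=O(1)$. Let $\cK$ be the response kernel of $X^0_\phi$, with paths avoiding a collar of $D_j$. Let $\vartheta$ be a smooth cutoff supported in the collar and equal to $1$ near $D_j$. Since $K\cK$ and $\cK K$ vanish in the collar,
$$\vartheta\cK\vartheta=K^{-1}[K,\vartheta]\,\cK\,[\vartheta,K]K^{-1}=\sum_{w,b}c(w,b)\,f_w\otimes g_b ,$$
where $w,b$ range over a compact annulus. By (\ref{far}), $|c(w,b)|\le C\eps^3|\varrho_w/E(b)|\max_{w'\sim b}m(w')$. Applying (\ref{far}) again to each $H_{g_b,f_w}(x)-H_{g_b,f_w}(D_j)$ and summing proves the claim.

Up to a constant, $X^j_\phi=X^0_\phi-N_j$. By (\ref{loops}), $\Cov(h(x)-h(D_j),-N_j)\le\Var N_j$. Hence $u^j_\phi(x)\le2V_0+2V_j+C$ and $\Sigma_j\le C\delta(V_j+1)$. Taking $\delta$ small bounds $V_j$.
\end{proof}

We can now pass to the limit. By (\ref{green2}) with $\chi\in C_c^\infty(U)$, the limit of $u^j_\phi$ is harmonic off the support of $\phi$. With Proposition \ref{cum}, this shows that $\pi$ times the covariance of $h-h(D_j)$ converges to
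$$u(x,y)=G(x,y)+R(x,y),$$
where $R$ is symmetric and harmonic in each variable. It is nonnegative because $u$ is. Write $u_y=u(\cdot,y)$ and $R_y=R(\cdot,y)$. The differences $R_y-R_{y_0}$ are bounded.

The measures $2\eps^2\sum u^j_\phi(x)\delta_x$ in (\ref{green2}) may leave a limiting mass $\sigma^d\ge0$ on $D_j$. It is the same for all $\phi$ of integral one, and it is zero if $j\ge1$. Let ${\rm hm}_y$ be harmonic measure from $y$. Letting $\phi$ concentrate at $y$, we conclude that
\begin{equation}\label{mu}
\mu^d_y(\chi):={\rm hm}_y(\chi)+\int_UR_y\,\Delta\chi+\sigma^d(\Delta\chi)
\end{equation}
is nonnegative for $d$-admissible $\chi$ with $\chi\ge0$ on $D_j$. It depends only on $\chi$ near $D_j$, and it is harmonic in $y$. Its total mass is bounded uniformly in $y$, by the uniform bound in Proposition \ref{cum} for the test function $\Delta\chi$ with $\chi=1$ near $D_j$.

\subsection{The Dirichlet condition}
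\begin{prop}\label{dirichlet}
For each $y\in U$, the function $R_y$ vanishes on $D_j$.
\end{prop}
\begin{proof}
Call an open arc $I\subset D_j$ {\bf good} if its tangent is nowhere diagonal. Write $\pm$ for $d=1\pm i$. Every test function on $I$ extends to a $d$-admissible function. For $H$ harmonic near $I$, the functional $\chi\mapsto\int_UH\Delta\chi$ is the distribution
$$\cB_\pm H=\p_nH+\p_s(\kappa_\pm H),\qquad\kappa_\pm=\frac{n\cdot(1\pm i)}{\tau\cdot(1\pm i)},$$
where $\tau$ is the tangent and $n$ is the inner normal. Since $\kappa_+\kappa_-=-1$, the function $\kappa=\kappa_+-\kappa_-$ does not vanish. It tends to infinity at the ends of a maximal good arc.

If both $\cB_\pm H$ are measures, then so are $\p_sH$ and $\p_nH$. The F.~and M.~Riesz theorem \cite{Ko}, in its local form, says that a measure which is the boundary distribution of a holomorphic function is absolutely continuous. Applying it to $\p H$ gives:
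\begin{equation}\label{riesz}
\text{if $\cB_+H$ and $\cB_-H$ are measures on an arc, both are absolutely continuous there.}
\end{equation}

{\it Step 1: products.} Fix a countable dense set of points $y\in U$. By Theorem \ref{limit}, for each $y$ there are nodes tending to $y$ with the following property. Real combinations $f$ of the two functions $f_w$ at the node have $\Phi_f\to\alpha S_+(\cdot,y)+\bar\alpha S_-(\cdot,y)$, with any prescribed $\alpha$. Likewise $\cH_g$ converges for $g(w)=\Re(\alpha\Phi_w(x))$ with $x\to y$. Let $\mathcal F$ and $\mathcal G$ be the infinite-dimensional real spaces spanned by these sequences.

For $f\in\mathcal F$ and $g\in\mathcal G$, normalize $H_{g,f}$ to vanish on the face $D_j$. By Lemma \ref{maxp} it is bounded near $D_j$. We may assume that all these functions converge there, and we keep the same names for the limits. They are bounded and harmonic, and
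\begin{equation}\label{product}
2\,\p H_{g,f}=\Phi_f\,\cH_g' ,
\end{equation}
which is not identically zero unless $f$ or $g$ is zero.

Lemma \ref{maxp} also shows that $H_{g,f}$, including its additive constant, depends continuously on $\Phi_f$ and $\cH_g$ near a contour. Now average (\ref{resp}) over the edges near $y$, and use Theorem \ref{limit}. It follows that each component of $\nabla_yu_y$ is a finite sum of functions $H_{g,f}$.

{\it Step 2: $\cB_+$ and $\cB_-$ are proportional.} Let $I$ be a maximal good arc. By Lemma \ref{signs}, only boundedly many corners of the face fail to be changes of a given $f$ or $g$. The boundary converges as a curve. So by Lemma \ref{law}, off a finite subset of $I$, the two distributions $\cB_\pm H_{g,f}$ are locally measures of the same sign. By (\ref{riesz}) they have densities there.

Apply this to all rational combinations of basis elements. At almost every $z\in I$ the two densities are bilinear forms in $(f,g)$ whose product is nonnegative. Two linear forms with nonnegative product are proportional. Hence the ratio of our forms depends on neither $f$ nor $g$. So there is a pair $(c_+(z),c_-(z))\ne(0,0)$ such that
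\begin{equation}\label{prop}
c_+(z)\,\cB_+H_{g,f}(z)=c_-(z)\,\cB_-H_{g,f}(z)\qquad\text{for all }f,g.
\end{equation}

{\it Step 3: $c_+=c_-$.} By Fatou's theorem and positivity, for almost every $y^*\in\p U$ the functions $R_y$ converge in $L^1(U)$ to a harmonic function $R_{y^*}$, as $y\to y^*$ along the normal. Then (\ref{mu}) holds at $y^*$ with ${\rm hm}_{y^*}=\delta_{y^*}$, and $\mu^\pm_y$ is the Poisson integral of $\mu^\pm_{y^*}$. Subtracting (\ref{mu}) at a fixed $y_0\in U$, we see that both $\cB_\pm(R_{y^*}-R_{y_0})$ are measures on $I$. By (\ref{riesz}),
\begin{equation}\label{atom}
\mu^\pm_{y^*}-\mu^\pm_{y_0}=\delta_{y^*}+\rho_\pm(y^*,z)\,dz\quad\text{on }I,
\end{equation}
with $\int_I|\rho_\pm(y^*,z)|\,dz$ bounded uniformly in $y^*$.

So for almost every $z\in I$, the density of $\mu^\pm_y-\mu^\pm_{y_0}$ at $z$ is a harmonic function of $y$. Its boundary measure is a unit mass at $z$ plus an absolutely continuous measure. Its gradient is $\cB_\pm(\nabla_yu_y)(z)$. By Step 1 and (\ref{prop}), $c_+$ times the first of these functions differs from $c_-$ times the second by a constant. Comparing the atoms gives $c_+=c_-$.

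{\it Step 4: good arcs.} We now know that $\p_s(\kappa H_{g,f})=0$ off a finite set. Take three-dimensional subspaces of $\mathcal F$ and $\mathcal G$. On any subarc avoiding a certain finite set, $\kappa H_{g,f}$ equals a constant $c(f,g)$, which is bilinear on these subspaces.

Given $f,g$, choose $f'\ne0$ with $c(f',g)=0$, and then $g'\ne0$ with $c(f,g')=c(f',g')=0$. The three corresponding functions vanish on the subarc, so $\tau\,\p H$ is purely imaginary there for each of them. By (\ref{product}),
$$\p H_{g,f}=\p H_{g,f'}\,\p H_{g',f}\big/\p H_{g',f'} .$$
Hence $\tau\,\p H_{g,f}$ is also imaginary, that is, $\p_sH_{g,f}=0$ off a finite set.

Let $H$ be a component of $\nabla_yu_y$. Both $\cB_\pm H$ are measures on all of $I$, so $H$ is absolutely continuous along $I$. Therefore $H$ and $\kappa H$ are both constant on $I$. Since $\kappa$ is not constant, $H=0$ on $I$. Thus $R_y-R_{y_0}$ vanishes on every good arc.

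{\it Step 5: the additive constant.} Let $y^*$ be a typical point of a good arc. By Step 4 and the symmetry of $R$, the function $R_{y^*}$ is a constant $V\ge0$. By (\ref{mu}), $\mu^+_{y^*}$ has total mass one. By (\ref{atom}) it has an atom of mass at least one at $y^*$. So it equals $\delta_{y^*}$.

Inserting the quadratic function from Lemma \ref{finite} into (\ref{mu}) gives $\pm\alpha_jV+\sigma^+(D_j)=0$. For $j=0$ both terms are nonnegative, and for $j\ge1$ we have $\sigma^+=0$. In either case $V=0$. So the total mass of the positive boundary measure of $R_{y_0}$ tends to zero as $y_0\to y^*$. By Step 4, the boundary measure of $R_y$ vanishes on all good arcs.

{\it Step 6: diagonal tangents.} It remains to treat the closed set $Y\subset D_j$ where the normal is parallel to, say, $1+i$. Let $\xi=\Re z+\Im z$, take $z_0\in Y$, and put $\xi_0=\xi(z_0)$. Slightly extend the component of $D_j\cap\{\xi=\xi_0\}$ containing $z_0$. This gives an arc $I'$ with nearly constant normal whose ends are off that level. For small $\beta>0$ let $Y'=Y\cap I'\cap\{|\xi-\xi_0|\le\beta\}$.

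The compact set $\xi(Y')$ is null by Sard's theorem. So there are smooth $\psi_l$, supported within $2\beta$ of $\xi_0$, such that $\psi_l\to0$ uniformly and $\psi_l'$ tends boundedly to the indicator of $\xi(Y')$. Let $\chi_l$ be admissible, equal to $\psi_l(\xi)$ near $I'$ and to zero near the rest of $D_j$, with a fixed cutoff in the bulk. Then $\p_s\chi_l\to0$ in $L^2(D_j)$, while $\p_n\chi_l\to\pm\sqrt2\,1_{Y'}$.

Let $H=u_y-u_{y_0}$, which is bounded near $D_j$. Since the $\mu^+_y$ have finite mass, $\int H\Delta\chi_l\to0$. Let $\tilde\chi_l$ be the harmonic function in a collar of $D_j$ with the same boundary values as $\chi_l$. Its normal derivative tends to zero in $L^2$. Green's formula for $H$ and $\chi_l-\tilde\chi_l$ therefore gives $\int_{Y'}H\,ds=0$.

So the boundary measures of $R_y$ and $R_{y_0}$ give $Y'$ the same mass. Letting $y_0\to y^*$ shows that this mass is zero. Finitely many sets $Y'$ cover $Y$.
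\end{proof}

\section{Conformal invariance of heights}\label{proof}
We now prove Theorem \ref{main}. It suffices to argue along a subsequence as above, on which $\E N$ also converges modulo $\Z^k$.

\subsection{The free field}
Restrict the operators to a compact set containing the supports. Then $\bf SA$ lies in the Schatten class of order $3$, so the limiting cumulants in Proposition \ref{cum} are $O(C^nn!)$. Hence the centered variables $\int(h-\E h)\phi$ with $\int\phi=0$ converge jointly in law. Call the limits $\fh(\phi)$. In terms of the regularized determinant \cite{Si}, the limit of the centered variable $X$ has the entire Laplace transform
\begin{equation}\label{laplace}
\E e^X=e^{\frac12\E X^2}\,{\det}_3(1+{\bf SA}).
\end{equation}

Let $\chi\in C_c^\infty(U)$ and ${\bf P}=\operatorname{diag}(1,0)$. The variable $\fh(\Delta\chi)$ corresponds to a multiple of ${\bf A}=(\bar\p\chi){\bf P}$. Integration by parts gives
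$${\bf S}\,(\bar\p\chi){\bf P}\,{\bf S}=\chi{\bf PS}-{\bf SP}\chi .$$
Since $\chi\bf P$ commutes with every $\bf A$, cyclic symmetry shows that all joint cumulants of order at least three involving $\fh(\Delta\chi)$ vanish. So these variables are jointly Gaussian, and they are independent of any family of variables $\fh(\phi)$ uncorrelated with them.

Let $\phi\in C_c^\infty(U)$ be arbitrary. Let $\vartheta$ be a cutoff which falls from $1$ to $0$ between the distances $2\delta$ and $\delta$ from $\p U$, and put $\chi=\vartheta\,G\phi$. Then
$$\phi=-\Delta\chi+\sum_{j=0}^k\phi_j,$$
where $\phi_j$ is supported near $D_j$, is bounded in $L^1$, and has $\int\phi_j=\int\phi\,\omega_j$. Moreover $\iint G\phi_j\phi_j=O(\delta)$. By Proposition \ref{dirichlet}, the limiting variance of $X^j_{\phi_j}$ tends to zero with $\delta$. Therefore
$$\int(h-\E h)\phi=-\int(h-\E h)\Delta\chi+\sum_{j=1}^k(N_j-\E N_j)\int\phi\,\omega_j+\text{error},$$
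where the error tends to zero in $L^2$ as $\eps\to0$ and then $\delta\to0$.

In the same way, each $N_j-\E N_j$ is approximated in $L^2$ by variables whose test functions have integral zero and are supported near $\p U$. So $N-\E N$ converges jointly with the field, to a centered vector $\bar N$ with values in a translate of $\Z^k$.

In the limit those approximating variables are uncorrelated with any fixed $\fh(\Delta\chi)$. The variance of $\fh(\Delta\chi)$ is $\frac1\pi\int|\nabla\chi|^2$, which tends to $\frac1\pi\iint G\phi\phi$. We conclude that
\begin{equation}\label{split}
\fh=\fh_0+\sum_{j=1}^k\bar N_j\,\omega_j ,
\end{equation}
where $\fh_0$ is the Gaussian free field with covariance $G/\pi$ and is independent of $\bar N$.

\subsection{The heights of the holes}
By (\ref{laplace}) and (\ref{split}), $\Theta(t)=\E e^{t\cdot\bar N}$ is entire. For $A\in C_c^\infty(U)$ put $\Lambda(A)=\E\exp(2i\int A\,\p\fh)$. Let $\cS$ be the operator with kernel $S_+/\pi$. Where $\Lambda(A)\ne0$, put $\cS_A=(1+\cS A)^{-1}\cS$. If $B$ and $A$ have disjoint supports, differentiating (\ref{laplace}) gives
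\begin{equation}\label{deriv}
\frac d{ds}\Big|_{s=0}\log\Lambda(A+sB)=\int B(z)\,(\cS_A-\cS)(z,z).
\end{equation}

Fix $j\ge1$. Let $\psi$ be a smooth real function equal to $1$ near $D_j$, and to $0$ near the other boundary components and on the supports of $A$ and $B$. Put $A'=A+2\pi i\,\bar\p\psi$ and $q=e^{2\pi i\psi}$. For small $A$, both $\Lambda(A)$ and $\Lambda(A')$ are nonzero.

The function $v=\cS_A\varphi$ is characterized by $(\bar\p+A)v=\varphi$ and $v=\cS\bar\p v$. The second condition holds for all compactly supported functions, by Cauchy's formula. Since $q-1$ has compact support in $U$, the condition is preserved under multiplication by $q^{-1}$. Hence $\cS_{A'}=q^{-1}\cS_Aq$, and (\ref{deriv}) takes the same value at $A$ and at $A'$.

We compute both values from (\ref{split}). The vector $\bar N$ is tilted by $t_l=2i\int A\,\p\omega_l$. Passing from $A$ to $A'$ adds $\pi\fh(\Delta\psi)$ to the exponent. This shifts $\fh_0$ by $\omega_j-\psi$, and changes $t$ to $t-\pi{\bf Q}e_j$.

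The functions $\p\omega_1,\dots,\p\omega_k$ are linearly independent on every disc. So $t$ ranges over an open subset of $\C^k$, and varying $B$ gives
$$\nabla\log\Theta(t-\pi{\bf Q}e_j)=\nabla\log\Theta(t)-e_j .$$
Thus $\Theta(t-\pi{\bf Q}e_j)=c_je^{-t_j}\Theta(t)$ for all $t$. Equivalently,
$${\mathbb P}(\bar N=n)\,e^{-\pi({\bf Q}n)_j}=c_j\,{\mathbb P}(\bar N=n+e_j).$$
These relations say that ${\mathbb P}(\bar N=n)$ is $\exp(-\frac\pi2n\cdot{\bf Q}n)$ times the exponential of an affine function.

Since $\bar N$ has mean zero, its law is the centered version of $\nu_m$, where $m$ is the limit of $\E N$ modulo $\Z^k$. The measure $\nu_m$ depends continuously on $m$ and commutes with integer translations. This completes the proof of Theorem \ref{main}. \hfill$\square$

\section{Other regions and boundary conditions}\label{rest}
The polyominos $P_\eps$ may be arbitrarily rough below the macroscopic scale, but the limiting region is assumed smooth, as in the main theorem of \cite{K1}. Proposition \ref{dirichlet} uses the tangent of $\p U$ in an essential way. We have not proved it for regions with corners or with fractal boundary.

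We do not determine $\E N$, which depends on the fine structure of the boundary.

When the boundary height is of order $1/\eps$, Kenyon and Okounkov \cite{KO} predict a free field in a complex structure determined by the limit shape. This is known for special families of regions, recently including large classes of lozenge polygons \cite{BGG,Hu}. Theorem \ref{main} confirms the prediction for domino tilings of smooth regions under (H), where the limit shape is horizontal. The general case remains open.

\end{document}
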